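\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref, a4wide}

\newtheorem{teor}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{Quest}{Question}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hel}{\mathrm{Hel}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\spin}{\mathfrak{s}}

\begin{document}

\title[Floer homology and the coexact spectrum]{Floer homology and lower bounds for the coexact spectrum of hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Floer homology bounds from below the first eigenvalue $\lambda_1^*$ on coexact $1$-forms of a hyperbolic rational homology sphere. The input is an arbitrary Heegaard diagram, together with the knot Floer homology of its cores. When the injectivity radius is bounded below, a suitable diagram recovers $\lambda_1^*$ up to factors polynomial in the volume. For the branched double cover of an alternating link with $n$ crossings we prove that $\lambda_1^*\geq c\,n^{-6}$, which answers a question of Lin and Lipnowski. For non-alternating links, $\lambda_1^*$ can be exponentially small in $n$.
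\end{abstract}
\maketitle

Let $Y$ be a closed oriented hyperbolic three-manifold with $b_1(Y)=0$, and let $\lambda_1^*$ be the first eigenvalue of its Laplacian on coexact $1$-forms. Lin and Lipnowski \cite{LL1} proved that $Y$ is an $L$-space whenever $\lambda_1^*>2$, so that non-trivial reduced Floer homology gives an \emph{upper} bound for $\lambda_1^*$. Lower bounds are more delicate. The eigenvalue can be exponentially small in the volume, even when the injectivity radius is bounded below \cite{Rudd}. The known lower bounds use the trace formula \cite{LL1,LL3}, a decomposition into geometrically controlled pieces \cite{McG,Jam,AAGLZ}, or an isoperimetric ratio involving the lengths of all closed curves \cite{LS,BC,Rudd}. In each case one needs to understand the metric first.

\begin{Quest}
Can one bound $\lambda_1^*$ from below using Floer homology and a topological description of $Y$, with no knowledge of the hyperbolic metric?
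\end{Quest}

In this paper we give a positive answer. Let $\Hd=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ be a Heegaard diagram for $Y$, and let $I(\Hd)$ be the number of points of $\boldsymbol\alpha\cap\boldsymbol\beta$. Two basepoints placed on opposite sides of an arc of $\alpha_j$ determine a knot $K_j\subset Y$. We choose one such knot for each $j$, and call these knots the \emph{cores} of $\Hd$. The \emph{breadth} $b(K)$ of a knot is the difference between the largest and the smallest rational Alexander grading in which $\HFK(Y,K)$ is non-zero. Set $b(\Hd)=\max_j b(K_j)$. Throughout the paper, $c$ and $C$ denote positive universal constants, which may change from line to line.

\begin{teor}\label{Thm1}
Let $Y$ be a hyperbolic rational homology sphere.
\begin{itemize}
\item[(a)] Every Heegaard diagram $\Hd$ for $Y$ satisfies
\[
\lambda_1^*\geq \frac{c}{I(\Hd)^4\,(1+b(\Hd))^2}.
\]
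\item[(b)] If $\mathrm{inj}(Y)\geq\epsilon$, then $Y$ has a Heegaard diagram with
\[
I(\Hd)\leq C_\epsilon\vol(Y),\qquad b(\Hd)\leq C_\epsilon \vol(Y)^4\left(1+\frac{1}{\sqrt{\lambda_1^*}}\right),
\]
where $C_\epsilon$ depends only on $\epsilon$.
\end{itemize}
\end{teor}

For the diagram in (b), the numbers $1+1/\sqrt{\lambda_1^*}$ and $1+b(\Hd)$ therefore agree up to factors polynomial in the volume. For the strong $L$-spaces of \cite{GL}, the estimate can be phrased in terms of the correction terms of $Y$ itself. Recall that a diagram is \emph{strong} if its Floer complex has exactly $|H_1(Y;\mathbb Z)|$ generators.

\begin{Cor}
If $\Hd$ is a strong Heegaard diagram for $Y$, then
\[
\lambda_1^*\geq c\, I(\Hd)^{-4}\Big(1+\max_\spin d(Y,\spin)-\min_\spin d(Y,\spin)\Big)^{-2}.
\]
\end{Cor}

The basic examples of strong $L$-spaces are the branched double covers $\Sigma(L)$ of non-split alternating links. Lin and Lipnowski asked for lower bounds on their first eigenvalue in terms of an alternating diagram \cite[Question 4]{LL1}. Our second result gives such a bound, as a special case of an inequality for all links.

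\begin{teor}\label{Thm2}
Let $L$ be a link such that $\Sigma(L)$ is a hyperbolic rational homology sphere. Consider a connected diagram of $L$ with $n$ crossings, whose Tait graph has $\tau$ spanning trees. Then
\[
\lambda_1^*(\Sigma(L))\geq \frac{c}{n^6}\left(\frac{\det L}{\tau}\right)^2.
\]
In particular, if the diagram is alternating then $\lambda_1^*(\Sigma(L))\geq c\,n^{-6}$.
\end{teor}

The ratio in Theorem \ref{Thm2} has a meaning in Floer theory. In Greene's spanning tree model \cite{Gre}, the complex $\widehat{\mathit{CF}}(\Sigma(L))$ has rank $\tau$ and Euler characteristic $\pm\det L$. A very small eigenvalue thus forces almost all of its generators to cancel in the Euler characteristic. The next result shows that this does happen, and that the bound for alternating links cannot be better than polynomial.

\begin{teor}\label{Thm3}
There are sequences of link diagrams with $n\to\infty$ crossings, whose branched double covers are hyperbolic rational homology spheres, such that:
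\begin{itemize}
\item[(a)] in one sequence the diagrams are alternating and $\lambda_1^*\leq Cn^{-2}$;
\item[(b)] in the other $\lambda_1^*\leq e^{-cn}$.
\end{itemize}
\end{teor}

The obstacle in Theorems \ref{Thm1} and \ref{Thm2} is that a diagram can be very far from the geometry of $Y$. Curves that are short in the diagram may be long in the hyperbolic metric, and conversely. We get around this by using areas and volumes of straight simplices, which are bounded however long their edges are. The result is the following inequality. Let $R(Y)$ be the largest radius of a Margulis tube in $Y$, with $R(Y)=0$ if there are none, and let $\scl$ denote stable commutator length.

\begin{teor}\label{Thm4}
Let $Y$ be a hyperbolic rational homology sphere with an arbitrary $\Delta$-complex structure. Join each vertex to a base point by a path, and let $g_\Delta\in\pi_1(Y)$ be the class of the edge $[v_0,v_1]$ of the tetrahedron $\Delta=[v_0,v_1,v_2,v_3]$. Then
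\[
\frac{1}{\sqrt{\lambda_1^*}}\leq C\,(1+R(Y))\sum_\Delta\big(1+\scl(g_\Delta)\big).
\]
\end{teor}

\begin{remark}
The relation between $\lambda_1^*$ and stable commutator length was discovered by Lipnowski and Stern \cite{LS}, and developed in \cite{Rudd,BC}. What is new in Theorem \ref{Thm4} is that it involves only finitely many elements, read off from any triangulation, and that their hyperbolic lengths play no role. Integrating $2$-forms over straight triangles to produce bounded classes goes back to Barge and Ghys \cite{BG}. The computation in \S\ref{straight} is close in spirit to Marasco's work on products of these classes \cite{Mar}. For the Laplacian on functions, upper bounds in terms of link diagrams were given by Lackenby \cite{Lac}.
\end{remark}

We stress that we do not prove the natural converse to the criterion of \cite{LL1}, namely that a sufficiently small eigenvalue prevents $Y$ from being an $L$-space. Theorem \ref{Thm1} uses the Floer homology of knots in $Y$, and Theorem \ref{Thm2} uses a chain complex and not its homology. We return to this in \S\ref{further}.

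\vspace{0.3cm}
\textit{Plan of the paper.} In \S\ref{helicity} we turn an eigenform into a bounded closed $2$-form of large helicity. In \S\ref{straight} we estimate the helicity of such forms and prove Theorem \ref{Thm4}. Heegaard diagrams are treated in \S\ref{heegaard} and link diagrams in \S\ref{links}. The examples of Theorem \ref{Thm3} are constructed in \S\ref{examples}, and \S\ref{further} lists some open questions.

\vspace{0.5cm}
\section{Helicity and Margulis tubes}\label{helicity}

From now on $Y=\Gamma\backslash\mathbb H^3$ is a hyperbolic rational homology sphere, and we write $\lambda=\lambda_1^*$. Every closed $2$-form $\omega$ on $Y$ has a primitive $\alpha$, and its \emph{helicity}
\[
\Hel(\omega)=\int_Y\alpha\wedge\omega
\]
does not depend on the choice of $\alpha$. If $P\colon Y\to Y$ is smooth of degree one, then $\Hel(P^*\omega)=\Hel(\omega)$. The goal of this section is the following.

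\begin{prop}\label{bounded}
If $\lambda\leq1$, there is a smooth closed $2$-form $\omega$ on $Y$ with
\[
|\Hel(\omega)|=\lambda^{-1/2}\qquad\text{and}\qquad\|\omega\|_\infty^2\leq C(1+R(Y)).
\]
\end{prop}

The operator $\ast d$ is self-adjoint on coexact $1$-forms, and its square is the Laplacian. So there is a real $1$-form $u$ with $\|u\|_{L^2}=1$ and $\ast du=\pm\sqrt\lambda\,u$. The form $\ast u$ is closed, with primitive $\pm u/\sqrt\lambda$, and therefore $|\Hel(\ast u)|=\lambda^{-1/2}$. However, $\ast u$ may be very large near short geodesics, and we will have to push it away from them.

\subsection{A pointwise estimate}
Fix $\varepsilon_0>0$ such that $2\varepsilon_0$ is less than the Margulis constant. The thick part of $Y$ is the set where the injectivity radius is at least $\varepsilon_0$. Its complement is a disjoint union of round tubes about closed geodesics.

\begin{lemma}\label{pointwise}
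If $\lambda\leq 1$ and $x\in Y$ is within distance $s$ of the thick part, then
\[
|u(x)|\leq Ce^{s}\,\|u\|_{L^2(B(x,1/2))}.
\]
\end{lemma}
\begin{proof}
Lift $x$ to $\tilde x\in\mathbb H^3$. By interior elliptic estimates, $|u(x)|^2\leq C\int_{B(\tilde x,1/2)}|u|^2$. The map $B(\tilde x,1/2)\to B(x,1/2)$ is at most $k$-to-one, where $k$ is the number of $g\in\Gamma$ with $d(\tilde x,g\tilde x)\leq 1$. Choose $\tilde y$ over the thick part with $d(\tilde x,\tilde y)\leq s$. For these $g$, the balls $B(g\tilde y,\varepsilon_0)$ are disjoint and lie in $B(\tilde x,s+1+\varepsilon_0)$. Comparing volumes gives $k\leq Ce^{2s}$.
\end{proof}

\subsection{Proof of Proposition \ref{bounded}}
We take $\omega=P^*(\ast u)$, where $P$ is the identity outside the tubes of radius at least $2$. There $|\omega|\leq C$ by Lemma \ref{pointwise}.

Consider a tube of radius $R\geq2$, with metric $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dt^2$. For $s\in[0,R]$, let $m(s)$ be the $L^2$ norm of $u$ on the set of points of $Y$ whose distance from the core lies in $[s-\frac12,s+\frac12]$. Then $m$ is continuous, $m\leq1$ and $\int_0^Rm^2\leq1$, so that $\int_0^Rm\leq\sqrt R$. Lemma \ref{pointwise} gives
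\begin{equation}\label{tube}
|u|\leq Ce^{R-s}\,m(s)\quad\text{on the torus } r=s.
\end{equation}
Choose a smooth function $w$ with $m<w\leq m+R^{-1/2}$, and put $\sigma(s)=\int_0^sw$. Then $0<\sigma'\leq2$ and $\sigma(R)\leq2\sqrt R$. So we can find a smooth non-decreasing function $h$ on $[0,R]$ which vanishes on $[0,R-1]$, equals $\sigma$ near $R$, and satisfies $h'\leq5\sqrt R$. The function $p=\sigma^{-1}\circ h$ vanishes on $[0,R-1]$, is the identity near $R$, and satisfies
\[
p'\cdot m(p)\leq p'\cdot w(p)=h'\leq5\sqrt R .
\]
On the tube we define $P(r,\theta,t)=(p(r),\theta,t)$. The resulting map $P\colon Y\to Y$ is smooth and homotopic to the identity, so $|\Hel(\omega)|=\lambda^{-1/2}$.

For $r\leq R-1$ the map $P$ factors through the core, so $\omega=0$. For $R-1\leq r\leq R$, the singular values of $dP$ are $p'$, $\sinh p/\sinh r$ and $\cosh p/\cosh r$, and the last two are at most $Ce^{p-R}$. By \eqref{tube},
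\[
|\omega|\leq C\left(p'e^{p-R}+e^{2(p-R)}\right)e^{R-p}\,m(p)\leq C(p'+1)\,m(p)\leq C\sqrt R.\eqno\qed
\]

\subsection{The size of the tubes}
Clearly $R(Y)\leq\mathrm{diam}(Y)$. We will use the following bound, due to White \cite{Whi}; see \cite[Theorem 9.1]{AL}. If $\pi_1(Y)$ has a presentation whose relators have total length $\ell$, then $\mathrm{diam}(Y)\leq C\ell$. Hence
\begin{equation}\label{white}
1+R(Y)\leq C\ell.
\end{equation}

\vspace{0.5cm}
\section{Straight simplices and quasimorphisms}\label{straight}

By a \emph{marked triangulation} of $Y$ we mean a $\Delta$-complex structure, together with a path from a base point to each vertex. Each tetrahedron $\Delta$ then has a \emph{first edge} $[v_0,v_1]$, which determines an element $g_\Delta\in\Gamma$. Recall that a function $\varphi\colon\Gamma\to\R$ is a \emph{homogeneous quasimorphism of defect at most $1$} if
\[
\varphi(g^k)=k\varphi(g)\qquad\text{and}\qquad|\varphi(gh)-\varphi(g)-\varphi(h)|\leq1
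\]
for all $g,h\in\Gamma$ and $k\in\mathbb Z$.

\begin{prop}\label{quasi}
For every marked triangulation of $Y$ there is a homogeneous quasimorphism $\varphi$ of defect at most $1$ such that
\[
\lambda^{-1/2}\leq C(1+R(Y))\sum_\Delta\big(1+|\varphi(g_\Delta)|\big).
\]
\end{prop}

\begin{proof}
If $\lambda>1$ we take $\varphi=0$. Otherwise we rescale the form of Proposition \ref{bounded}, and obtain $\omega=d\alpha$ with $\|\omega\|_\infty=1$ and
\begin{equation}\label{hel}
\lambda^{-1/2}\leq C(1+R(Y))\,|\Hel(\omega)|.
\end{equation}
We keep the same names for the lifts of $\alpha$ and $\omega$ to $\mathbb H^3$. Let $o\in\mathbb H^3$ be a lift of the base point, and set
\[
q(g)=\int_{[o,go]}\alpha .
\]
A geodesic triangle has area at most $\pi$, so $|q(gh)-q(g)-q(h)|\leq\pi$ by Stokes' theorem. The homogenization $\bar q(g)=\lim q(g^k)/k$ thus satisfies $|q-\bar q|\leq\pi$, and $\varphi=\bar q/4\pi$ has defect at most $1$. By \eqref{hel}, it suffices to prove that
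\begin{equation}\label{goal}
|\Hel(\omega)|\leq\sum_\Delta\big(\pi|q(g_\Delta)|+\pi^2+2\big).
\end{equation}

Homotope the identity of $Y$ by dragging each vertex to the base point along its path, and then straighten all simplices \cite[Chapter 6]{Thu}. This represents the fundamental class by a signed sum of straight tetrahedra. The one coming from $\Delta$ lifts to $[v_0,v_1,v_2,v_3]\subset\mathbb H^3$ with $v_0=o$ and $v_1=g_\Delta o$. We denote it by $\Delta$ again. It has volume less than $2$, and its faces have area at most $\pi$. Degenerate simplices have zero Jacobian, so these bounds apply to them too.

For $v\in\mathbb H^3$ put $h_v(x)=\int_{[v,x]}\alpha$. By the Poincar\'e lemma, $\alpha=dh_v+\beta_v$, where $\beta_v$ is obtained by integrating $\omega$ along the geodesics issuing from $v$. At distance $r$ from $v$ we have
\[
|\beta_v|\leq\int_0^r\frac{\sinh s}{\sinh r}\,ds\leq1 .
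\]
As $\omega$ is closed, it follows that
\begin{equation}\label{stokes}
\left|\int_\Delta\alpha\wedge\omega-\int_{\partial\Delta}h_{v_0}\,\omega\right|\leq2 .
\end{equation}
For a straight triangle $T=[w_0,w_1,w_2]$ define
\[
\Phi(T)=\int_Th_{w_0}\,\omega .
\]
This number is unchanged by the action of $\Gamma$, so $\Phi$ is a cochain on $Y$. Three of the faces of $\Delta$ have first vertex $v_0$, and on each of them the integral of $h_{v_0}\omega$ is the value of $\Phi$. On the remaining face $T=[v_1,v_2,v_3]$ we use the identity
\[
h_{v_0}(x)=h_{v_1}(x)+q(g_\Delta)-\int_{[v_0,v_1,x]}\omega ,
\]
whose last term is at most $\pi$ in absolute value. It gives
\[
\left|\int_Th_{v_0}\,\omega-\Phi(T)\right|\leq\pi\big(|q(g_\Delta)|+\pi\big).
\]
Together with \eqref{stokes}, this shows that
\[
\left|\int_\Delta\alpha\wedge\omega-\Phi(\partial\Delta)\right|\leq\pi|q(g_\Delta)|+\pi^2+2 .
\]
We have no control over the size of $\Phi$. But the terms $\Phi(\partial\Delta)$ cancel when we sum over the fundamental cycle, and \eqref{goal} follows.
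\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm4}]
The group $H_1(Y;\mathbb Z)$ is finite, so $\scl$ is defined on all of $\Gamma$. A homogeneous quasimorphism of defect at most $1$ satisfies $|\varphi(g)|\leq2\,\scl(g)$; this is the elementary half of Bavard duality \cite[Chapter 2]{Cal}. Now apply Proposition \ref{quasi}.
\end{proof}

\vspace{0.5cm}
\section{Heegaard diagrams}\label{heegaard}

We need two facts about knot Floer homology. Let $K\subset Y$ be a knot, and let $F$ be a rational Seifert surface of minimal genus, whose boundary wraps $p$ times around $K$. By Ni's theorem \cite{Ni}, in the form given in \cite[\S2]{NW},
\begin{equation}\label{ni}
b(K)=1-\frac{\chi(F)}{p}.
\end{equation}
Since $\scl([K])\leq\max(0,-\chi(F))/2p$ \cite[Chapter 2]{Cal}, this implies that $\scl([K])\leq b(K)/2$. Second, suppose that $Y$ is an $L$-space and that $K$ is \emph{Floer simple}, meaning that $\HFK(Y,K)$ has rank $|H_1(Y;\mathbb Z)|$. Then \cite[\S5]{NW}
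\begin{equation}\label{niwu}
1-\frac{\chi(F)}{p}=\max_\spin\big(d(Y,\spin+\mathrm{PD}[K])-d(Y,\spin)\big).
\end{equation}

\subsection{Proof of Theorem \ref{Thm1}(a)}
Write $I=I(\Hd)$, and let $g$ be the genus of $\Sigma$. As $b_1(Y)=0$, the intersection matrix of $\Hd$ is invertible. So every curve contains an intersection point, and $g\leq I$. The graph $\boldsymbol\alpha\cup\boldsymbol\beta$ has $I$ vertices and $2I$ edges, and its complement has at most $4I$ regions. Add edges between its vertices, without disconnecting any region, until all regions are discs. By Euler's formula, the resulting graph has at most $CI$ edges.

This graph is the $1$-skeleton of a cell structure on $Y$. The $2$-cells are the regions and the compressing discs bounded by the $\alpha$ and $\beta$ curves, and there are two $3$-cells. Pass to the barycentric subdivision, and order the vertices of each simplex by the dimension of the corresponding cell. There are at most $CI$ tetrahedra, and every first edge is half of an edge of our graph.

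Let $U$ be the $\alpha$-handlebody, and let $A_j\subset U$ be the co-oriented disc bounded by $\alpha_j$. Choose the base point in the simply connected set $U\setminus\bigcup A_j$. Let $a_j\in\Gamma$ be the class of a loop in $U$ that crosses $A_j$ once and misses the other discs. The core $K_j$ is freely homotopic to $a_j^{\pm1}$. Join each vertex on $\Sigma$ to the base point by a path whose interior lies in $U\setminus\bigcup A_j$. If the vertex lies on $\alpha_j$, we require the path to leave it on the positive side of $A_j$. Choose the remaining paths arbitrarily.

A half-edge is either contained in an $\alpha$ curve, or meets $\boldsymbol\alpha$ in at most one of its endpoints. So every $g_\Delta$ is trivial or equal to some $a_j^{\pm1}$, and $\scl(g_\Delta)\leq b(\Hd)/2$. The diagram also gives a presentation of $\Gamma$ of total length $I$. Theorem \ref{Thm4} and \eqref{white} now give
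\[
\lambda^{-1/2}\leq CI^2\,(1+b(\Hd)).\eqno\qed
\]

\begin{proof}[Proof of the Corollary]
If $\Hd$ is strong, then $Y$ is an $L$-space. The complex computing $\HFK(Y,K_j)$ has the same generators as $\widehat{\mathit{CF}}(\Hd)$, and its homology has rank at least $|H_1(Y;\mathbb Z)|$. Hence each core is Floer simple. By \eqref{ni} and \eqref{niwu}, we have $b(\Hd)\leq\max d-\min d$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm1}(b)}
In this subsection the constants $C$ may depend on $\epsilon$. We write $V=\vol(Y)$, which is bounded below, and $\Lambda=1+\lambda^{-1/2}$. Choose a simplicial triangulation of $Y$ whose simplices are geodesic and $C$-bilipschitz to the standard one \cite{Bre}. It has at most $CV$ simplices.

Choose a spanning tree of the $1$-skeleton and a spanning tree of the dual graph. Let $\Sigma$ be the boundary of a regular neighborhood of the $1$-skeleton. The $\alpha$ curves are the meridians of the edges outside the first tree. The $\beta$ curves come from the triangles whose dual edges lie outside the second tree. This is a Heegaard diagram with $I\leq CV$. Its intersection matrix $M$ is the corresponding block of the coboundary map $\delta$ on $1$-cochains.

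We first bound $M^{-1}$. Let $x$ be a $1$-cochain that vanishes on the first tree. Removing an edge from the dual tree splits the tetrahedra into two sets, and summing the identity $\delta\delta x=0$ over one of them gives
\[
\|\delta x\|_\infty\leq CV\|Mx\|_\infty .
\]
Let $W$ be the Whitney map from cochains to forms, defined by a smooth partition of unity with bounded gradients that is subordinate to the open stars of the vertices. It satisfies $dW=W\delta$, $\int_eWx=x(e)$ and $\|W\delta x\|_\infty\leq C\|\delta x\|_\infty$. Write $Wx=df+\eta$ with $\eta$ coexact. Elliptic estimates for $d+d^*$ on balls of radius $\epsilon$ give
\[
\|\eta\|_\infty\leq C\big(\|\eta\|_{L^2}+\|d\eta\|_\infty\big)\leq CV^{1/2}\Lambda\,\|\delta x\|_\infty .
\]
Each value $x(e)$ is the integral of $\eta$ over the loop formed by $e$ and the first tree, which has length at most $CV$. Therefore $\|x\|_\infty\leq CV^{5/2}\Lambda\|Mx\|_\infty$, and all entries of $M^{-1}$ are at most $CV^{5/2}\Lambda$ in absolute value.

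Now let $\mathbf x$ and $\mathbf y$ be two generators of the Floer complex. Connect them by embedded arcs in the $\alpha$ and $\beta$ curves, to form a $1$-cycle $\xi$. There is a rational $2$-chain $D$ on $\Sigma$ with
\[
\partial D=\xi+\sum s_i\alpha_i+\sum t_i\beta_i .
\]
Intersecting with the $\beta$ curves shows that $Ms=\pm(\xi\cdot\beta_i)_i$, and $\sum_i|\xi\cdot\beta_i|\leq CI$. Hence $|s_j|\leq CV^{7/2}\Lambda$. Up to sign, the difference of the Alexander gradings of $\mathbf x$ and $\mathbf y$ for $K_j$ is the difference of the multiplicities of $D$ at the two basepoints. This is the coefficient of $\partial D$ on the arc of $\alpha_j$ between them, so it is at most $1+|s_j|$ in absolute value. Thus $b(\Hd)\leq CV^{7/2}\Lambda\leq CV^4\Lambda$.\qed

\vspace{0.5cm}
\section{Branched double covers}\label{links}

Fix a connected diagram of $L$ with $n$ crossings on a sphere $S^2\subset S^3$, and color its regions black and white. The Tait graph $G$ has the white regions as vertices and the crossings as edges. Its planar dual $G^*$ has the black regions as vertices. We will show that the quasimorphism of Proposition \ref{quasi} defines a current in $G$ that almost satisfies Kirchhoff's two laws.

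\subsection{A decomposition of the double cover}\label{decomposition}
Place a small ball $B_e$ around each crossing $e$, so that $L$ lies in $S^2$ outside these balls. The complement of the balls is cut by $S^2$ into two closed $3$-balls $P_+$ and $P_-$. The boundary of $P_+$ consists of the truncated regions and the upper hemispheres of the $\partial B_e$, and similarly for $P_-$.

In $Y=\Sigma(L)$, each $B_e$ lifts to a solid torus $W_e$, and each of $P_\pm$ lifts to two balls. Fix a lift $P^0$ of $P_+$. Every truncated region $F$ has one lift $F^0$ in $\partial P^0$ and a second lift $F^1$. A lift of $P_-$ contains $F^0$ for all regions of one color, and $F^1$ for all regions of the other color. We put the base point in $P^0$. As $P^0$ is simply connected, every path with endpoints in $P^0$ defines an element of $\Gamma$.

The equator of $\partial B_e$ is divided by $L$ into four arcs $q_1,q_2,q_3,q_4$. We orient and number them counterclockwise, with $q_1$ and $q_3$ in white regions. We orient the edge $e$ of $G$ from the region of $q_1$ to that of $q_3$, and the dual edge from the region of $q_2$ to that of $q_4$. Each $q_i$ has a lift $q_i^0$ in $P^0$ and a second lift $q_i^1$, and together they form a loop
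\[
\gamma_i=q_i^0\,(q_i^1)^{-1}\subset\partial W_e .
\]
The lifts of the two hemispheres show that $\gamma_1+\gamma_2+\gamma_3+\gamma_4$ and $\gamma_1-\gamma_2+\gamma_3-\gamma_4$ vanish in $H_1(\partial W_e)$. Hence $\gamma_3=-\gamma_1$ and $\gamma_4=-\gamma_2$. The loops $\gamma_1$ and $\gamma_2$ meet once, so they form a basis.

The overstrand at $e$ is parallel in $B_e$ to a diagonal of the upper hemisphere, and the preimage of this diagonal is a meridian of $W_e$. The diagonal is homotopic in the hemisphere to $q_1q_2$ or to $q_2q_3$, according to the type of the crossing. So the meridian is $\gamma_2-\varepsilon(e)\gamma_1$, where $\varepsilon(e)=\pm1$ is the Goeritz sign of the crossing, up to a global convention. In particular $\gamma_1$ generates $\pi_1(W_e)$. Let $g_e\in\Gamma$ be its class. Then in $\Gamma$ we have
\begin{equation}\label{corners}
\gamma_1=g_e,\qquad\gamma_3=g_e^{-1},\qquad\gamma_2=g_e^{\varepsilon(e)},\qquad\gamma_4=g_e^{-\varepsilon(e)}.
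\end{equation}
The boundary of $F^1$ consists of arcs of the branch locus, which lie in $P^0$, and of the arcs $q_i^1$ at the corners of $F$. This gives the following relation.
\begin{equation}\label{relation}
\text{The product of the loops $\gamma_i$ at the corners of $F$, in cyclic order, is trivial in $\Gamma$.}
\end{equation}

Let $B$ and $B^*$ be the vertex-edge incidence matrices of $G$ and $G^*$, and let $\varepsilon$ be the diagonal matrix of signs. Planar duality gives $B(B^*)^T=0$. The \emph{degree} of a region is its number of corners. The degrees of the regions of each color add up to $2n$.

\begin{prop}\label{current}
If $Y=\Sigma(L)$ is a hyperbolic rational homology sphere, there is a real function $j$ on the crossings such that
\begin{equation}\label{laws}
|(Bj)(F)|\leq\deg F,\qquad|(B^*\varepsilon j)(F')|\leq\deg F'
\end{equation}
for all white regions $F$ and black regions $F'$, and
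\begin{equation}\label{sumj}
\lambda^{-1/2}\leq C(1+R(Y))\sum_e\big(1+|j(e)|\big).
\end{equation}
Moreover $1+R(Y)\leq Cn$.
\end{prop}

\begin{proof}
The eight arcs $q_i^0,q_i^1$ divide $\partial W_e$ into four squares. For each of the two types of crossing, fix a triangulation of the solid torus which has these arcs as edges and whose simplices are embedded. Use it on every $W_e$. Triangulate each lifted region as the cone on its boundary, and then do the same for the four balls. Order the vertices so that those of the solid tori come first, then the centers of the regions, and then the centers of the balls.

Every tetrahedron has at least two vertices in the solid tori. So its first edge either lies in some $W_e$, or is one of the $2n$ arcs of the branch locus outside the solid tori. Each such edge lies in a bounded number of tetrahedra. In particular there are at most $Cn$ tetrahedra, and $1+R(Y)\leq Cn$ by \eqref{white}.

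Join the vertices of $P^0$ to the base point inside $P^0$. Join every other vertex of $W_e$ to the disc $W_e\cap P^0$ by a path in $W_e$, fixed once and for all in the model, and continue inside $P^0$. Choose the remaining paths arbitrarily. With this marking, the arcs of the branch locus outside the solid tori represent the identity, and every edge of $W_e$ represents $g_e^k$ with $|k|\leq C$.

Let $\varphi$ be given by Proposition \ref{quasi}, and put $j(e)=\varphi(g_e)$. Then \eqref{sumj} follows from the homogeneity of $\varphi$. If a product of $k$ elements is trivial, then the sum of their values under $\varphi$ is at most $k$ in absolute value. Applying this to \eqref{relation}, and using \eqref{corners}, we obtain \eqref{laws}.
\end{proof}

\subsection{Kirchhoff's laws}
By the matrix-tree theorem applied to the Goeritz matrix,
\[
\det L=\Big|\sum_T\prod_{e\in T}\varepsilon(e)\Big|,
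\]
where $T$ runs over the spanning trees of $G$. The following estimate is a form of Kirchhoff's classical formula for the currents in a network.

\begin{lemma}\label{kirchhoff}
If $\det L\neq0$, then every real function $j$ on the crossings satisfies
\[
\|j\|_\infty\leq\frac{\tau}{\det L}\big(\|Bj\|_1+\|B^*\varepsilon j\|_1\big).
\]
\end{lemma}
\begin{proof}
Delete one row from each of $B$ and $B^*$, and call the results $\bar B$ and $\bar B^*$. By Euler's formula, the matrix
\[
A=\begin{pmatrix}\bar B\\ \bar B^*\varepsilon\end{pmatrix}
\]
is square. All minors of $\bar B$ and $\bar B^*$ are $0$ or $\pm1$, and the non-zero maximal minors correspond to the spanning trees of $G$ and $G^*$ respectively. The spanning trees of $G^*$ are the complements of those of $G$. So the Laplace expansion of $\det A$ along the two blocks has exactly $\tau$ non-zero terms, and each is $\pm1$.

If all signs $\varepsilon(e)$ are $+1$, then $AA^T$ is block diagonal, and both blocks have determinant $\tau$. Hence $|\det A|=\tau$, and all the terms have the same sign. In general, the term indexed by $T$ is multiplied by $\prod_{e\notin T}\varepsilon(e)$, so $|\det A|=\det L$.

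In a cofactor of $A$, one of the two blocks keeps all of its rows. The non-zero terms of its Laplace expansion are thus indexed by distinct spanning trees of $G$, or of $G^*$, and each is $\pm1$. So all cofactors are at most $\tau$ in absolute value, and all entries of $A^{-1}$ are at most $\tau/\det L$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $j$ be as in Proposition \ref{current}. By \eqref{laws} and Lemma \ref{kirchhoff}, we have $\|j\|_\infty\leq4n\tau/\det L$. Since $\tau\geq\det L$, the inequality \eqref{sumj} gives
\[
\lambda^{-1/2}\leq Cn^3\,\frac{\tau}{\det L}.
\]
In an alternating diagram all the signs $\varepsilon(e)$ are equal, so $\tau=\det L$.
\end{proof}

\begin{remark}\label{refined}
For an alternating diagram one can also use the spectrum of the Tait graph. Let $\mu$ be the smaller of the first positive eigenvalues of the normalized Laplacians of $G$ and $G^*$. Write $j=j_1+j_2$, with $j_1$ in the row space of $B$ and $j_2$ in the row space of $B^*$. These two spaces are orthogonal complements. By \eqref{laws},
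\[
\mu\|j_1\|_2^2\leq\sum_F\frac{(Bj)(F)^2}{\deg F}\leq2n,
\]
and the same bound holds for $j_2$. Hence $\|j\|_1\leq2n/\sqrt\mu$. As $\mu\leq2$, we conclude from \eqref{sumj} that
\[
\lambda_1^*(\Sigma(L))\geq\frac{c\,\mu}{n^2\,(1+R(\Sigma(L)))^2}.
\]
\end{remark}

\vspace{0.5cm}
\section{Examples}\label{examples}

Consider the standard alternating diagram of the Borromean rings. Its underlying graph is the $1$-skeleton of an octahedron, and both $G$ and $G^*$ are complete graphs on four vertices. Let $X$ be the complement of the interiors of the six solid tori $W_e$ in its double cover. By \S\ref{decomposition}, the interior of $X$ is glued from four ideal octahedra by reflections in their faces, with four octahedra around each edge. Taking the octahedra to be regular, hence right-angled, we get a complete hyperbolic metric of finite volume. We also fix a Riemannian metric on the compact manifold $X$.

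Filling $\partial W_e$ along $s_e=p_e\gamma_1+q_e\gamma_2$ corresponds to replacing the crossing $e$ by a rational tangle. This tangle has a diagram whose number of crossings is the sum of the partial quotients of $|p_e/q_e|$. We write $|s_e|=(p_e^2+q_e^2)^{1/2}$.

A class $\phi\in H^1(X;\R)$ defines two functions on the crossings, $j(e)=\phi(\gamma_1)$ and $k(e)=\phi(\gamma_2)$. The relations \eqref{relation} hold in $H_1(X)$, and they say that $Bj=0$ and $B^*k=0$. These equations have a $6$-dimensional space of solutions. The image of $H^1(X;\R)$ in $H^1(\partial X;\R)$ also has dimension $6$, so every solution comes from some $\phi$. Finally $b_1(X)=6$, because the double cover of the Borromean rings is a rational homology sphere.

\begin{lemma}\label{test}
Fix $\phi\neq0$. If all the $|s_e|$ are large enough, the filled manifold $Y$ is hyperbolic. If moreover $b_1(Y)=0$, then
\[
\sqrt{\lambda_1^*(Y)}\leq C_\phi\max_e\frac{|\phi(s_e)|}{|s_e|}.
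\]
\end{lemma}
\begin{proof}
By Thurston's Dehn surgery theorem \cite{Thu}, for long slopes $Y$ is hyperbolic, and $X$ embeds in $Y$ as the complement of the filling tori with uniformly bounded bilipschitz constant. Let $\delta$ be the maximum in the statement, and fix a closed form $\alpha$ on $X$ representing $\phi$. On a fixed collar of each $\partial W_e$, choose a closed $1$-form $\beta_e$ with period $\phi(s_e)$ on $s_e$ and with $|\beta_e|\leq C\delta$. Let $\chi_e$ be a fixed cutoff function which is supported in this collar and equals $1$ near $\partial W_e$.

Near $\partial W_e$, the form $\alpha'=\alpha-\sum\chi_e\beta_e$ is closed and has period zero on $s_e$. So it extends as a closed form over the filling tori, and $\|d\alpha'\|_{L^2}\leq C\delta$. On the complement of the collars in $X$, the coexact part of $\alpha'$ is a closed form representing $\phi$. Its $L^2$ norm is therefore bounded below by a positive constant depending only on $\phi$. The lemma follows from the variational characterization of $\lambda_1^*$.
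\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
For (a), replace each crossing by a twist region with $m$ crossings of the same type, so that $s_e=\gamma_1-\varepsilon(e)\,m\gamma_2$. The new diagram is connected and alternating, with $n=6m$ crossings, so its double cover is a rational homology sphere. Choose $\phi$ so that $j$ is a triangle in $G$ and $k=0$. Then $|\phi(s_e)|\leq1$ and $|s_e|\geq m$, and Lemma \ref{test} gives $\lambda_1^*\leq Cm^{-2}$.

For (b), choose integer vectors $j\in\ker B$ and $k_0\in\ker B^*$ with no zero entries, and let $\phi$ correspond to the pair $(j,\sqrt2\,k_0)$. Each number $-\sqrt2\,k_0(e)/j(e)$ is a quadratic irrational, so its partial quotients are bounded. Let $p_e/q_e$ be either its $m$-th or its $(m+1)$-st convergent. Then the diagram has $n\leq Cm$ crossings, and
\[
\frac{|\phi(s_e)|}{|s_e|}\leq\frac{C}{q_e^2}\leq Ce^{-cm}.
\]
It remains to arrange that $b_1=0$. Fill the six tori one at a time. At each step, at most one slope on the next torus is rationally null-homologous, so one of the two convergents lowers $b_1$ by one. As $b_1(X)=6$, we end with a rational homology sphere. For large $m$, Lemma \ref{test} gives $\lambda_1^*\leq e^{-cn}$.
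\end{proof}

\vspace{0.5cm}
\section{Limitations and further directions}\label{further}

\subsection{A converse to the spectral criterion}
The $L$-space condition concerns the Floer homology of $Y$ alone, and we have not been able to bound $\lambda_1^*$ from below using only this condition. Theorem \ref{Thm2} suggests the following question.

\begin{quest}
Fix $\epsilon>0$. Is there a constant $k$ such that every hyperbolic $L$-space with injectivity radius at least $\epsilon$ satisfies $\lambda_1^*\geq(2+\vol(Y))^{-k}$?
\end{quest}

By Theorem \ref{Thm1}, this holds if and only if every such $L$-space has a Heegaard diagram for which both $I(\Hd)$ and $b(\Hd)$ are bounded by a polynomial in the volume.

\subsection{Exponents and constants}
We have not computed the constant in Theorem \ref{Thm2}. In any case the bound tends to zero with $n$, so it cannot be used to verify the inequality $\lambda_1^*>2$ on an infinite family. There is also a gap between the exponents in Theorems \ref{Thm2} and \ref{Thm3}. It comes in part from estimating every straight triangle by the maximum of the eigenform, which is wasteful unless many triangles pile up where the eigenform is large.

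\begin{quest}
Does every hyperbolic branched double cover of an alternating link with $n$ crossings satisfy $\lambda_1^*\geq c\,n^{-2}$?
\end{quest}

\end{document}
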